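# Isolated Singularities of the Lane–Emden Equation at the Second Critical Exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study positive solutions of $-\Delta u=u^p$ in a punctured ball of $\mathbb R^N$, where $p=\frac{N+1}{N-3}$. For this supercritical exponent the angular profiles solve the Yamabe equation on $S^{N-1}$ and form a noncompact family, so a solution could concentrate along rays ending at the origin. We impose no symmetry, energy bound or growth condition. First, for $N\ge6$, we prove that the limiting profile is unique in $L^2$, by means of a one-sided Łojasiewicz–Simon inequality that allows bubbling. We then exclude concentration for $N\ge8$. In these dimensions $u\le C|x|^{-2/(p-1)}$, and every nonremovable singularity converges at a power rate to one explicit, possibly anisotropic, homogeneous solution. Finally, we identify this solution from a conserved Pohozaev integral.

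## 1 Introduction

This paper deals with positive $C^2$ solutions of the Lane–Emden equation
$$-\Delta u=u^p\quad\text{in }B_1\setminus\{0\}\subset\mathbb R^N.\tag{1.1}$$
The origin is called removable if $u$ extends to a $C^2$ solution in $B_1$. The equation describes a polytropic gas in gravitational equilibrium. Its isolated singularities were classified by Lions [12] for $1<p<\frac N{N-2}$, by Aviles [1] for $p=\frac N{N-2}$, by Gidas and Spruck [9] for $\frac N{N-2}<p<\frac{N+2}{N-2}$, and by Caffarelli, Gidas and Spruck [6] for $p=\frac{N+2}{N-2}$.

For $p>\frac{N+2}{N-2}$, Bidaut-Véron and Véron [4] used the method of Simon [17] to prove convergence to a homogeneous solution, *under the assumption*
$$u(x)\le C|x|^{-\frac2{p-1}}\quad\text{near }0.\tag{1.2}$$
Their work leaves open whether (1.2) is automatic. The same assumption is made in the recent extension by Xu and Yang [21].

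Our purpose is to remove this assumption at the second critical exponent. From now on,
$$p=\frac{N+1}{N-3},\qquad n=N-1,\qquad m=\frac2{p-1}=\frac{n-2}2,\qquad\lambda=\frac{n(n-2)}4 .$$
Thus $p=\frac{n+2}{n-2}$ is the Sobolev exponent in dimension $n$. At this exponent, blow-up sequences may lose energy along curves; see Wang and Wei [19] and Fu, Wang and Zhang [8]. Solutions that concentrate along a curve as the exponent approaches this value were constructed by del Pino, Musso and Pacard [7].

Set $v(t,\theta)=r^mu(r\theta)$, where $t=\ln r$ and $\theta\in S^n$. Then (1.1) becomes
$$v_{tt}+v_t=\mathcal E'(v),\qquad\mathcal E(v)=\int_{S^n}\Big(\frac12|\nabla_\theta v|^2+\frac\lambda2v^2-\frac{|v|^{p+1}}{p+1}\Big).\tag{1.3}$$
The stationary equation $\mathcal E'(\omega)=0$ is the Yamabe equation. By [14, 6], its set of nonnegative solutions is
$$\mathfrak S=\{0\}\cup\{\omega_\xi:\xi\in\mathbb R^N\},\qquad\omega_\xi(\theta)=\lambda^{m/2}\big(\sqrt{1+|\xi|^2}-\xi\cdot\theta\big)^{-m}.$$
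All the $\omega_\xi$ have the same energy $E_0=\mathcal E(\omega_0)$, and they concentrate at a point as $|\xi|\to\infty$. Our first result shows that the profile is unique despite this lack of compactness.

**Theorem 1.1.** *Let $N\ge6$, and let $u$ be a positive solution of (1.1). There exist $\omega\in\mathfrak S$, $\beta>0$ and a finite, possibly empty, set $\Sigma\subset S^n$ such that*
$$\|r^mu(r\,\cdot)-\omega\|_{L^2(S^n)}=O(r^\beta)\quad\text{as }r\to0.$$
*The same rate holds in $C^2$ on compact subsets of $S^n\setminus\Sigma$.*

A point of $\Sigma$ corresponds to a ray along which $u$ concentrates. The main result of the paper is that there are no such rays when $N\ge8$.

**Theorem 1.2.** *Let $N\ge8$, and let $u$ be a positive solution of (1.1). Then (1.2) holds. Moreover, either the origin is removable, or there exist a unique $\xi\in\mathbb R^N$ and some $\beta>0$ such that*
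$$\|r^mu(r\,\cdot)-\omega_\xi\|_{C^2(S^n)}=O(r^\beta)\quad\text{as }r\to0.\tag{1.4}$$

The vector $\xi$ can be read off from $u$ near any sphere centered at the origin. Define the force
$$\mathbf F(u)=\int_{\partial B_r}\Big[\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\Big)\nu-u_\nu\nabla u\Big],$$
where $\nu$ is the outer normal. By the Pohozaev identity it does not depend on $r$.

**Theorem 1.3.** *Let $N\ge8$. There is an increasing homeomorphism $\Phi:[0,\infty)\to[0,E_0)$, depending only on $N$, such that $\mathbf F(u)=\Phi(|\xi|)\xi/|\xi|$ in case (1.4). In particular, every positive solution of (1.1) satisfies the sharp bound $|\mathbf F(u)|<E_0$, and a nonremovable singularity is asymptotically radial if and only if $\mathbf F(u)=0$.*

We make three remarks on the proofs. First, we need to show that $u$ has finite energy. For this we use the pairing of superlevel intervals from OpenAI's proof of the Hénon–Lane–Emden conjecture [15], taken along rays as in Mitidieri [13].

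Second, Simon's theorem requires a compact orbit, which we do not have. We use instead the fact that the interaction of positive bubbles lowers the energy, which goes back to Bahri and Coron [2]. Related Łojasiewicz–Simon inequalities are due to Brendle [5] and to Jin, Xiong and Zhou [10]. Our version, Lemma 3.1, also records that the unstable direction of each bubble cannot raise the energy.

Third, a thin tube of bubbles carries an almost conserved tension. On a ray of concentration this tension is a multiple of $E_0$. We show that bending, narrowing or rapid oscillation of the tube would push it below that value, so the tube cannot shrink to the origin. The argument uses only cross-sections selected by a maximal function, a device of Lin and Rivière [11].

The errors in this argument are of order $H^m$, where $H$ is the width of the tube, and they must be $o(H^2)$. This is the reason for the restriction $N\ge8$, and **we do not settle (1.2) for $4\le N\le7$**. The same restriction $n\ge7$ appears in the exclusion of type II blow-up for the critical heat equation by Wang and Wei [20].

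Section 2 contains the energy estimates. Theorem 1.1 is proved in Section 3, and Theorems 1.2 and 1.3 in Section 4. A pointwise estimate and the Łojasiewicz–Simon inequality are proved in Appendices A and B.

## 2 Energy Estimates

After a dilation we may assume that $u$ is defined in $B_4\setminus\{0\}$. Constants may depend on $N$ and $u$, and $G$ denotes the fundamental solution of $-\Delta$ in $\mathbb R^N$.

Testing (1.1) with a high power of a cutoff function gives
$$\int_{B_r(x)}u^p\le Cr^{m+1}\tag{2.1}$$
whenever $u$ is a solution in $B_{2r}(x)$. Summing over dyadic annuli shows that (2.1) also holds for $x=0$, and that (1.1) holds across the origin in the sense of distributions.

**Lemma 2.1.** *We have $u\in L^{p+1}(B_1)\cap H^1(B_1)$.*

**Proof.** Put $a=\frac{N-2}2=m+\frac12$. For $t<0$ define
$$\varphi=e^{at}u(e^t\theta),\qquad g=e^{(a+2)t}u(e^t\theta)^p .$$
Then $\varphi=e^{\sigma t}g^{1/p}$ with $\sigma=\frac1{mp}>0$, and $\iint g\varphi=\int_{B_1}u^{p+1}$. By (2.1), $\iint g=\int_{B_1}|x|^{-a}u^p<\infty$.

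The function $u-G*(u^p1_{B_1})$ is harmonic in $B_1$ and belongs to $C^1(\overline{B_1})$. Hence
$$\varphi=\Gamma*g+\varphi^0,\qquad\Gamma(t,\theta,\theta')=c_N(2\cosh t-2\theta\cdot\theta')^{-a},\qquad|\varphi^0_t|\le Ce^{at},$$
where $*$ means convolution in $t$ and integration in $\theta'$.

For almost every $\theta$ and every $\mu>0$, the components of $\{t<0:g(t,\theta)>\mu\}$ are bounded intervals. On such an interval $I$, we have $g=\mu$ at the left endpoint and $g\ge\mu$ at the right endpoint. Therefore
$$\int_I\varphi_t\,dt\ge\sigma\mu^{1/p}\int_Ie^{\sigma t}\,dt.\tag{2.2}$$
For $T<0$, let $g_T=\int_0^\infty\sum1_I\,d\mu$, where the sum runs over the components with midpoint larger than $T$. Then $g_T$ is bounded and supported in $\{t\ge2T\}$, and it increases to $g$ as $T\to-\infty$. We have
$$\iint g_T\varphi_t=\iint g_T\,(\Gamma_t*g_T)+\iint g_T\,\big(\Gamma_t*(g-g_T)\big)+\iint g_T\varphi^0_t,$$
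with absolutely convergent integrals. The first term vanishes because $\Gamma_t$ is odd in $t$. The third is at most $C\int_{B_1}u^p$.

The second term is a superposition of integrals $\int_I\int_{I'}\Gamma_t(t-t')\,dt'\,dt$, in which the midpoint of $I$ lies to the right of that of $I'$. Each of these is nonpositive. Indeed, $\Gamma_t$ is odd and negative for $t>0$, while $1_I*1_{-I'}$ is symmetric and nonincreasing about a positive point.

Using (2.2) and letting $T\to-\infty$, we obtain $\frac{\sigma p}{p+1}\iint g\varphi\le C$. The bound for $\nabla u$ follows from Caccioppoli's inequality on dyadic annuli, since $|x|^{-2}u^2\le u^{p+1}+|x|^{-n}$. ∎

Next define
$$\mathsf e=\frac12|\nabla_\theta v|^2+\frac\lambda2v^2-\frac{v^{p+1}}{p+1}-\frac12v_t^2,\qquad E(t)=\int_{S^n}\mathsf e .$$
By (1.3),
$$\partial_t\mathsf e=v_t^2+\operatorname{div}_\theta(v_t\nabla_\theta v),\qquad E'(t)=\|v_t\|_2^2 .\tag{2.3}$$

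**Lemma 2.2.** *The function $E$ is bounded on $(-\infty,0]$, and*
$$\sup_{t\le0}\int_{t-1}^t\int_{S^n}\big(v^{p+1}+|\nabla_\theta v|^2+v_t^2\big)<\infty .$$

**Proof.** Let $I=\frac12\|v\|_2^2$ and $V=\int_{S^n}v^{p+1}$. Multiplying (1.3) by $v$ gives
$$\big(e^t(2E-I')\big)'=\tfrac2ne^tV .$$
By Lemma 2.1, the monotone function $e^t(2E-I')$ is integrable near $-\infty$, so it tends to zero there. Thus
$$M(t):=\int_{-\infty}^te^{t'-t}V(t')\,dt'=nE(t)-\frac n2I'(t).$$
Integrate this against a bump function supported in $(t-1,t+1)$ and nonincreasing on $(t,t+1)$. We have $E\le E(0)$, and $M\ge e^{-1}M(t)$ on $(t,t+1)$. Hence, for $t\le-1$,
$$M(t)\le C+C\int_{t-1}^tI\le C+CM(t)^{2/(p+1)} .$$
So $M$ is bounded. Caccioppoli's inequality bounds the gradient terms, and the monotonicity of $E$ completes the proof. ∎

We also use the following consequences of Pacard's monotonicity formula and $\varepsilon$-regularity theorem; see [16] and [8, Section 2]. The quantitative form of (2) follows from the usual one by the linear local maximum principle.

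**Lemma 2.3.** *Let $u$ be a smooth positive solution in $B_R(x)$, and let $\Theta=R^{-1}\int_{B_R(x)}u^{p+1}$.*

1. *For $r\le R/2$, we have $\int_{B_r(x)}(|\nabla u|^2+u^{p+1})\le C(\Theta)r$.*
2. *There is $\varepsilon_0>0$ such that $R^mu(x)\le C\Theta^{1/(p+1)}$ if $\Theta\le\varepsilon_0$.*

Lemmas 2.2 and 2.3 give the scale-invariant bound
$$\int_{B_r(x)}(|\nabla u|^2+u^{p+1})\le Cr\qquad\text{for }0<2r\le|x|\le1.\tag{2.4}$$

## 3 Uniqueness of the Limiting Profile

In this section $n\ge5$.

### 3.1 A one-sided Łojasiewicz–Simon inequality

Stereographic projection identifies $H^1(S^n)$ with $\dot H^1(\mathbb R^n)$. It turns $\mathcal E$ into $\int(\frac12|\nabla w|^2-\frac{|w|^{p+1}}{p+1})$, which we still call $\mathcal E$. It turns the $\omega_\xi$ into the bubbles
$$U_{z,\mu}(y)=\mu^{-m}U\Big(\frac{y-z}\mu\Big),\qquad U(y)=\Big(1+\frac{|y|^2}{n(n-2)}\Big)^{-m}.$$
We write $\|\cdot\|_*$ for the norm of $\dot H^{-1}(\mathbb R^n)$, and we use two classical facts.

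**Nondegeneracy** [3]. The kernel of $\mathcal L=-\Delta-pU^{p-1}$ in $\dot H^1$ is the tangent space to the family of bubbles. On $L^2$, the operator $\mathcal L$ has one negative eigenvalue $-\kappa^2$. It is simple, its eigenfunction $\psi$ decays exponentially, and $\mathcal L\ge0$ on $\psi^\perp$.

**Bubble decomposition** [18]. Suppose that $w_j\ge0$, that $\mathcal E(w_j)$ is bounded and that $\|\mathcal E'(w_j)\|_*\to0$. Then, along a subsequence and for some $k\ge0$,
$$w_j=\sum_{i=1}^kU_{z_i,\mu_i}+o(1)\ \text{ in }\dot H^1,\qquad\frac{\mu_i}{\mu_l}+\frac{\mu_l}{\mu_i}+\frac{|z_i-z_l|^2}{\mu_i\mu_l}\to\infty\quad(i\ne l),\tag{3.1}$$
where the parameters depend on $j$. In particular, $\mathcal E(w_j)\to kE_0$ and $\int w_j^{p+1}\to nkE_0$.

**Lemma 3.1.** *Assume (3.1), and put $g_j=\mathcal E'(w_j)$. Let $d_j\le\|g_j\|_*$ be the $\dot H^{-1}$ distance from $g_j$ to the span of the functions $\psi((\cdot-z_i)/\mu_i)$. Then*
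$$\mathcal E(w_j)-kE_0\le C(n,k)\,d_j\|g_j\|_*+o(\|g_j\|_*^2).$$

The proof is in Appendix B.

### 3.2 Proof of Theorem 1.1

We prove the following more precise statement.

**Proposition 3.2.** *There exist $\omega\in\mathfrak S$, $\beta\in(0,1)$, $\rho_0>0$, a finite set $\Sigma\subset S^n$ and integers $k_\theta\ge1$ for $\theta\in\Sigma$, such that for all sufficiently negative $t$,*
$$\int_{-\infty}^t\|v_t\|_2^2+\|v(t)-\omega\|_2^2\le Ce^{2\beta t},\tag{3.2}$$
$$\Big|\int\zeta\,\mathsf e(t)-\int\zeta\,d\mathsf e_\infty\Big|\le C\|\zeta\|_{C^1}e^{\beta t}\qquad\text{for all }\zeta\in C^1(S^n).\tag{3.3}$$
*Here $\mathsf e_\infty$ is the sum of a bounded density and $E_0\sum_{\theta\in\Sigma}k_\theta\delta_\theta$. Moreover,*
$$\rho^mv(t,\theta)\le C\rho^{\frac1{p+1}}\qquad\text{if }e^{\beta t/2}\le\rho\le\min\{\rho_0,\tfrac14\operatorname{dist}(\theta,\Sigma)\}.\tag{3.4}$$

**Proof.** We proceed in three steps.

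**Step 1.** Let $D(t)=E(t+2)-E(t-1)$, which tends to zero as $t\to-\infty$. We claim that some $t^*\in(t,t+1)$ satisfies
$$\|v_t(t^*)\|_2+\|\mathcal E'(v(t^*))\|_{H^{-1}}\le CD(t)^{1/2}.\tag{3.5}$$

The function $Z=v_t$ solves $Z_{tt}+Z_t=(-\Delta_\theta+\lambda-pv^{p-1})Z$. Since $n\ge5$, the Sobolev and Hölder inequalities give
$$\|v^{p-1}Z\|_{H^{-2}}\le C\Big(\int v^{p+1}\Big)^{2/n}\|Z\|_2 .$$
Define $q>1$ by $\frac1q=\frac2n+\frac12$. By Lemma 2.2, on the interval $(t-1,t+2)$,
$$\|Z\|_{L^q(L^2)}+\|Z_{tt}+Z_t\|_{L^q(H^{-2})}\le CD(t)^{1/2}.$$
The intermediate derivative inequality, which follows from Mikhlin's theorem for Hilbert-valued functions, yields $\|Z_t\|_{L^q(H^{-1})}\le CD(t)^{1/2}$ on $(t,t+1)$. As $\mathcal E'(v)=Z_t+Z$, the claim follows.

**Step 2.** We prove (3.2) and (3.3). By (3.5), the bubble decomposition applies to $v(t^*)$ along every sequence $t\to-\infty$. Hence $E(-\infty)$ is an integer multiple of $E_0$. Applying Lemma 3.1 along sequences, we find for all sufficiently negative $t$ that
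$$E(t-1)-E(-\infty)\le\mathcal E(v(t^*))-E(-\infty)\le C\big(E(t+2)-E(t-1)\big).$$
Thus $E(t)-E(-\infty)$ decays geometrically. By (2.3), this gives (3.2) for some $\omega\in L^2$. Since $\omega$ is the weak limit of $v(t^*)$, it belongs to $\mathfrak S$.

Estimate (3.3), for some distribution $\mathsf e_\infty$, follows from (2.3), (3.2) and Lemma 2.2. We identify $\mathsf e_\infty$ along the times $t^*$. There $v_t\to0$ in $L^2$, and $v$ is the sum of $\omega$, finitely many concentrating bubbles, and a term tending to zero in $H^1$. Each concentrating bubble contributes an atom of mass $E_0$.

**Step 3.** We prove (3.4). Multiplying (1.3) by $\phi v$, where $\phi$ has compact support, gives
$$\frac1n\iint\phi v^{p+1}=\iint\phi\,\mathsf e+\iint\phi v_t^2-\frac14\iint v^2(\partial_t^2-\partial_t+\Delta_\theta)\phi .$$
Take for $\phi$ a cutoff at scale $\rho$ around $(t,\theta)$ whose support avoids $\Sigma$. By (3.2) and (3.3),
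$$\rho^{-1}\iint\phi v^{p+1}\le C\big(\rho^{n-2}+\rho^{-1}e^{\beta t}+\rho^{-2}e^{2\beta t}\big)\le C\rho .$$
Now (3.4) follows from Lemma 2.3(2). ∎

**Proof of Theorem 1.1.** The $L^2$ estimate is (3.2). By (3.4), $v$ is locally bounded away from $\Sigma$, uniformly in $t$. There $v-\omega$ solves a linear elliptic equation with bounded coefficients, and interior $L^q$ and Schauder estimates give the $C^2$ rate. ∎

## 4 Classification of Singularities

In this section $n\ge7$, so that $m>2$. We show that $\Sigma$ is empty.

Suppose instead that $e_N\in\Sigma$, and put $k=k_{e_N}$. Write $x=(y,s)\in\mathbb R^n\times\mathbb R$, and define the tension density
$$\tau=\frac12|\nabla_yu|^2-\frac12u_s^2-\frac{u^{p+1}}{p+1}.$$
For every test function $\phi$, equation (1.1) gives
$$\partial_s\tau=\operatorname{div}_y(u_s\nabla_yu),\qquad\frac1n\int\phi u^{p+1}=\int\phi\tau+\int\phi u_s^2-\frac14\int u^2\Delta\phi.\tag{4.1}$$

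### 4.1 Choice of scales

Let $\gamma=\beta/4$. By (3.4), there is $c\in(0,1)$ such that, for small $s$, we have $|y|^mu<1$ whenever $Cs^{1+2\gamma}\le|y|\le cs$. Define the width
$$h(s)=\max\{|y|:\ |y|\le cs,\ |y|^mu(y,s)\ge1\},$$
with $h(s)=0$ if this set is empty. Then $h$ is upper semicontinuous, and $h(s)\le Cs^{1+2\gamma}$. The next lemma is proved in Appendix A.

**Lemma 4.1.** *Let $s_0$ be small and $0<8H\le L\le cs_0/2$. Suppose that $h\le H$ on $[s_0-L,s_0+L]$. Then, for $2H\le|y|\le L/4$ and $|s-s_0|\le L/4$,*
$$u\le C\big(H^m|y|^{2-n}+L^{-m}\big),\qquad|\nabla u|\le C\big(H^m|y|^{1-n}+L^{-m-1}\big),$$
*where $C$ depends only on $N$.*

If $h$ vanished near $0$, we could let $H\to0$ and conclude that $\mathsf e_\infty$ has no atom at $e_N$. Hence $h(s)>0$ for arbitrarily small $s$. We now select pieces of the ray on which $h$ changes by a large factor.

**Lemma 4.2.** *Let $A\ge4$. There exist an open interval $J\ni0$, a point $\bar s\in J$, numbers $H=H_j\to0$, and rescalings $u_j(x)=L_j^mu(s_j^*e_N+L_jx)$ with the following properties for large $j$. On each compact interval $J'\subset J$, with $C=C(A,J')$,*
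$$u_j\le C(H^m|y|^{2-n}+1),\quad|\nabla u_j|\le C(H^m|y|^{1-n}+1)\qquad\text{for }CH\le|y|\le\tfrac1C,\tag{4.2}$$
$$\Big|\int_{|y|<\sqrt H}\tau_j\,dy-kE_0\Big|\le CH^m,\tag{4.3}$$
*where $\tau_j$ is the tension density of $u_j$. Furthermore, with $C_0$ independent of $A$,*
$$\max_{|y|=H}u_j(y,0)\ge H^{-m},\qquad\max_{H/2\le|y|\le2H}\big(H^mu_j+H^{m+1}|\nabla u_j|\big)(y,\bar s)\le C_0A^{-m}.\tag{4.4}$$

**Proof. Step 1.** We choose the scales. For large $i$, let $s_i$ be the least $s>0$ with $h(s)\ge A^{-i}s^{1+\gamma}$, and set
$$l_i=\min\{\ln(s_i/s_{i+1}),\ln A\}.$$
Since $s_i\downarrow0$, we have $\sum l_i=\infty$. Thus $l_{i-1}\ge i^{-2}$ for infinitely many $i$. Starting from such an index, increase $i$ as long as $l_i>2l_{i-1}$. This process stops because $l_i\le\ln A$. So there are arbitrarily large $i$ with
$$l_{i-1}\ge i^{-2},\qquad l_i\le2l_{i-1}.$$

For these $i$, put $s^*=s_i$, $H^*=h(s_i)$, $L=s^*(e^{l_{i-1}}-1)$ and $s'=s^*e^{-l_i}$. Then
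$$H^*/L\le A^{1-i}i^2\to0,\qquad L\le(A-1)s^*,\qquad s'\ge\max\{s^*-2L,\ s^*/A\}.$$
The definition of the $s_i$ also gives
$$h(s)\le AH^*(s/s^*)^{1+\gamma}\ \text{ for }s<s^*+L,\qquad h(s)\le H^*/A\ \text{ for }s<s'.\tag{4.5}$$

Pass to a subsequence along which $(s'-s^*)/L\to a\in[-2,0]$, and take
$$H=H^*/L,\qquad J=\big(a-\tfrac1{2A^2},\,1\big),\qquad\bar s=a-\tfrac1{4A^2}.$$
The interval $J$ corresponds to original heights $s\ge s^*/A^2$. Properties (4.2) and (4.4) follow from the definition of $H^*$, (4.5) and Lemma 4.1.

**Step 2.** We show that $F(s,\rho)=\int_{|y|<\rho}\tau\,dy$ is almost constant. In the setting of Lemma 4.1, and for $2H\le\rho_1\le\rho_2\le L/4$,
$$\int_{\rho_1<|y|<\rho_2}|\tau|\,dy\le C\big((H/\rho_1)^{2m}+(\rho_2/L)^n\big).\tag{4.6}$$
Suppose that $H/L$ is small. At the radius $\rho=L(H/L)^{m/(n-1)}$, identity (4.1) and Lemma 4.1 give $|\partial_sF|\le C(H/L)^m/L$. Together with (4.6), this shows that $F(s,\rho)$ varies by at most $C(H/L)^m$ as long as $|s-s_0|\le L/4$ and $\rho$ is comparable to $\sqrt{HL}$.

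Fix $b<1$. By (4.5), we may apply this observation at each height $s\le s^*+bL$, with
$$\bar H(s)=4AH^*(s/s^*)^{1+\gamma},\qquad\bar L(s)=\tfrac c4\min\{s,\ s^*+L-s\}$$
in place of $H$ and $L$. Summing over successive intervals, we find that $F(s,(\bar H\bar L)^{1/2})$ has a limit $F_0$ as $s\to0$, and that
$$\big|F(s,(\bar H\bar L)^{1/2})-F_0\big|\le C\int_0^s\Big(\frac{\bar H}{\bar L}\Big)^m\frac{d\sigma}{\bar L(\sigma)}\le C(A,b)\Big(\frac{H^*}L\Big)^m .$$

**Step 3.** It remains to show that $F_0=kE_0$. Let $\zeta$ be a cutoff on $S^n$ that equals $1$ near $e_N$ and is supported within distance $\rho$ of it. Let $\chi\in C_c^\infty(1,2)$ have integral $1$, and consider
$$r^{-1}\int\chi(|x|/r)\,\zeta(x/|x|)\,\tau\,dx\qquad\text{as }r\to0.$$
By Step 2, (4.6) and (2.4), this equals $F_0+O(\rho)+o(1)$. On the support of $\zeta$ we also have
$$|x|^n\tau=\mathsf e+O\big(v^2+v_t^2+\rho|\nabla_\theta v|^2\big).$$
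By Proposition 3.2 and Lemma 2.2, the same integral therefore equals $kE_0+O(\rho)+o(1)$. Letting $\rho\to0$ proves (4.3). ∎

### 4.2 Rigidity of a thin tube

Fix a smooth cutoff $0\le\eta\le1$ on $\mathbb R^n$ that equals $1$ for $|y|\le1$ and vanishes for $|y|\ge2$. Omitting the index $j$, set
$$w=\eta(y/\sqrt H)\,u_j,\qquad Z=w_s,\qquad K(s)=\int_{\mathbb R^n}Z^2\,dy .$$
The next proposition is the main estimate of the paper.

**Proposition 4.3.** *For every compact interval $J'\subset J$,*
$$\int_{J'}K\le CH^2,\qquad\int_{J'}K^{1/2}\big(1+\|\nabla_yw\|_2\big)\,ds=o(H).$$

**Proof.** We use five steps. All estimates are locally uniform in $J$.

**Step 1.** We prove the first inequality. By (4.2), we have $-\Delta w=w^p+f$, where $f$ is supported in $\sqrt H\le|y|\le2\sqrt H$ and $|f|\le C/H$. The Sobolev inequality, (4.2) and (4.3) give
$$\|f(s)\|_*\le CH^{m/2}=o(H),\qquad\mathcal E(w(s))=kE_0+\tfrac12K(s)+O(H^m).\tag{4.7}$$

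Put $\Lambda w=y\cdot\nabla_yw+mw$. Using (2.4) for $|y|\le CH$ and (4.2) elsewhere, we obtain
$$\int_{J'}\int w^{p+1}\le C,\qquad\int_{J'}\big(\|w\|_2^2+\|\Lambda w\|_2^2\big)\le CH^2.\tag{4.8}$$
Since $\mathcal E$ is invariant under dilations, $\int(\Delta_yw+w^p)\Lambda w\,dy=0$. Also $\int Z\Lambda Z\,dy=-K$. Hence
$$\frac d{ds}\int Z\Lambda w\,dy=-K-\int f\Lambda w\,dy=-K+O(H^m).$$
Multiply by the square of a cutoff in $s$ and integrate. The Cauchy–Schwarz inequality and (4.8) then give $\int_{J'}K\le CH^2$.

**Step 2.** We estimate $Z_s$. Choose a cutoff $\chi(s)$ that equals $1$ near $J'$ and is supported in a compact interval $J''\subset J$. Put $W=pw^{p-1}$. Then
$$-\Delta(\chi Z)=\chi WZ+(\chi f)_s-\chi'f-2(\chi'Z)_s+\chi''Z .$$
Let $P_d=e^{-d\sqrt{-\Delta_y}}$ be the Poisson semigroup. Convolving with $G$ and differentiating, we get for $s\in J'$
$$Z_s(s)=\frac12\int\operatorname{sgn}(s'-s)\,P_{|s-s'|}(\chi WZ)(s')\,ds'+\mathcal R(s),\qquad\int_{J'}\|\mathcal R\|_*=o(H).\tag{4.9}$$
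Indeed, the terms containing $f$ are controlled by Plancherel's theorem and (4.7). The last two terms are supported at a positive distance from $J'$. They contribute at most $C\int_{J''}\|Z\|_1\le CH^{n/4}\int_{J''}\|Z\|_2=o(H)$.

On $\{w>0\}$ define the local length $\ell=w^{-1/m}$, so that $W=p\ell^{-2}$ and $w^{p+1}=\ell^{-n}$. For a set $\Omega\subset\{w>0\}\cap(\mathbb R^n\times J'')$, put
$$T_s(\Omega)=\Big\|\int P_{|s-s'|}\big(1_\Omega W|Z|\big)(s')\,ds'\Big\|_* .$$
The Poisson and Newtonian kernels are positive. Thus $T_s(\Omega)$ bounds the contribution of any subset of $\Omega$ to (4.9).

Given $R\ge1$, let $\mathcal N_s$ be the set of points $(y',s')$ with $|s-s'|\le R\,\ell(y',s')$. Since $\|P_dg\|_*\le Cd^{1-n/2}\|g\|_1$, Fubini's theorem gives
$$\int_{J'}T_s(\mathcal N_s^c)\,ds\le CR^{2-n/2}\iint\ell^{-n/2}|Z|\le CR^{2-n/2}H.\tag{4.10}$$
We claim that, for every set $\Omega$ independent of $s$,
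$$\int_{J'}T_s(\Omega\cap\mathcal N_s)\,ds\le C_R\,H\Big(\int_\Omega w^{p+1}\Big)^{1/n}.\tag{4.11}$$

To prove this, fix $s$ and set
$$\mathcal A(s)=\int_{\mathcal N_s}\ell^{-1}Z^2,\qquad\vartheta(y')=\int1_{\Omega\cap\mathcal N_s}\ell^{-3}\,ds',\qquad X(y')=\int1_{\Omega\cap\mathcal N_s}\ell^{-n-1}\,ds',$$
and $\mathcal B(s)=\int X\,dy'$. For every $b>0$,
$$\vartheta\le\int_{\mathbb R}\min\{b,R/|d|\}^3\,dd+b^{2-n}X\le CRb^2+b^{2-n}X .$$
Hence $\vartheta\le C_RX^{2/n}$. Now let $\|\nabla\varphi\|_2=1$. We have $|P_d\varphi|\le\mathcal M\varphi$, where the maximal function satisfies $\|\mathcal M\varphi\|_{p+1}\le C$. Therefore
$$\int_{\Omega\cap\mathcal N_s}\ell^{-2}|Z|\,\mathcal M\varphi\le\mathcal A^{1/2}\Big(\int\vartheta\,(\mathcal M\varphi)^2\Big)^{1/2}\le C_R\,\mathcal A^{1/2}\mathcal B^{1/n}.$$
By Fubini's theorem, $\int\mathcal A\,ds\le CRH^2$ and $\int\mathcal B\,ds\le2R\int_\Omega w^{p+1}$. Hölder's inequality now proves (4.11).

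Taking $R=1$ in (4.10) and (4.11), we conclude that
$$\int_{J'}\|Z_s\|_*\,ds\le CH.\tag{4.12}$$

**Step 3.** We describe most of the cross-sections. Note that $\mathcal E'(w(s))=Z_s+f$. Call $s$ *regular* if
$$K(s)^{1/2}+\|\mathcal E'(w(s))\|_*\le H^{1/2}.$$
By Steps 1 and 2, the other values of $s$ have measure $o(1)$ in every compact subset of $J$. By (4.7), along any sequence of regular values, $w(s)$ has a subsequence of the form (3.1) with exactly $k$ bubbles. In particular, $V(s)=\int w^{p+1}\,dy$ tends to $nkE_0$ in measure.

Multiply the equation for $w$ by $\phi(s)w$, as in (4.1). Using (4.7), (4.8) and Step 1, we get $\int\phi V\to nkE_0\int\phi$ for all $\phi\in C_c^\infty(J)$. By Scheffé's lemma and (4.7),
$$V\text{ and }\|\nabla_yw\|_2^2\text{ converge in }L^1_{\rm loc}(J).\tag{4.13}$$

For $\alpha>0$, call $(y,s)$ an *$\alpha$-core point* if, with $\ell=\ell(y,s)$,
$$\int_{|y'-y|<\ell}w(y',s)^2\,dy'\ge\alpha\ell^2 .$$
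This notion is scale invariant. Let $\mathcal O_\alpha$ be the set of all other points of $\{w>0\}$ with $s\in J''$. We claim that
$$\lim_{\alpha\to0}\limsup_{j\to\infty}\int_{\mathcal O_\alpha}w^{p+1}=0.\tag{4.14}$$

Along a sequence of regular values, $w^{p+1}=\sum U_{z_i,\mu_i}^{p+1}+o(1)$ in $L^1$. After rescaling at any one bubble, $w\to U$ in $L^2_{\rm loc}$. Given $\rho$, take $\alpha$ small depending only on $\rho$. Then all points of the rescaled ball $\{|y|<\rho\}$ are $\alpha$-core points, except for a set of measure $o(1)$.

Each regular cross-section of $\mathcal O_\alpha$ therefore carries mass at most $k\int_{|y|>\rho}U^{p+1}+o(1)$, uniformly in $s$. The remaining cross-sections contribute $o(1)$ by (4.13). This proves (4.14).

**Step 4.** In view of Step 1 and (4.13), it suffices to prove that $K/H^2\to0$ in measure on $J'$. Suppose that, along a subsequence, $K\ge c_0H^2$ on a subset of $J'$ of measure at least $c_0>0$. We select one cross-section in this set.

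Fix $\delta>0$. By (4.10), (4.11) and (4.14), we can choose first $R$ and then $\alpha$ so that, for large $j$,
$$\int_{J'}\big(T_s(\mathcal N_s^c\cup\mathcal O_\alpha)+\|\mathcal R(s)\|_*\big)\,ds\le\delta H .$$
Chebyshev's inequality and the weak-type maximal inequality then provide regular values $s_j\in J'$ such that
$$K(s_j)\ge c_0H^2,\qquad\|Z_s(s_j)\|_*\le CH,\qquad T_{s_j}(\mathcal N_{s_j}^c\cup\mathcal O_\alpha)+\|\mathcal R(s_j)\|_*\le C\delta H,\tag{4.15}$$
$$\int_{J''\cap\{|s-s_j|<d\}}K\le CH^2d\qquad\text{for all }d>0.\tag{4.16}$$
Here $C$ does not depend on $\delta$. Decompose $w(s_j)$ as in (3.1). All the $\mu_i$ tend to zero, because the support of $w(s_j)$ shrinks to a point.

Let $(y,s)\in\mathcal N_{s_j}$ be an $\alpha$-core point. By (4.16), $\|w(s)-w(s_j)\|_2\le CRH\ell$. Hence, for large $j$,
$$\ell^{-2}\int_{|y'-y|<\ell}w(y',s_j)^2\,dy'\ge\alpha/2 .$$
By Hölder's inequality, the remainder in (3.1) contributes $o(1)$ to the left side. Since $U\in L^2$, the $i$-th bubble contributes little unless $\ell/\mu_i+\mu_i/\ell+|y-z_i|/\mu_i$ is bounded. So, for every sufficiently large $\rho$ independent of $j$, all these points lie in the union of the sets
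$$\Omega_i=\big\{|y-z_i|<\rho\mu_i,\quad|s-s_j|<\rho\mu_i,\quad\rho^{-2}<\ell/\mu_i<\rho^2\big\}.$$
By (3.1), these sets are disjoint for large $j$. Let $Y_i$ be the contribution of $\Omega_i$ to the integral in (4.9). Then (4.15) gives
$$\Big\|Z_s(s_j)-\sum_iY_i\Big\|_*\le C\delta H.\tag{4.17}$$

**Step 5.** We identify $Y_i$. Put
$$\hat w(y,s)=\mu_i^mw(z_i+\mu_iy,\ s_j+\mu_is),\qquad\hat Z=H^{-1}\hat w_s .$$
By (4.16), $\int_{-d}^d\|\hat Z\|_2^2\le Cd$ for every fixed $d$ and large $j$. Thus $\hat w\to U(y)$ in $L^2_{\rm loc}(\mathbb R^N)$. By (2.4) and $2(p-1)<p+1$, we also have $\hat w^{p-1}\to U^{p-1}$ in $L^2_{\rm loc}$. The rescaling preserves $\|f\|_*=o(H)$. Hence a weak limit $Z^\infty$ of $\hat Z$ satisfies
$$Z^\infty_{ss}=\mathcal LZ^\infty,\qquad\int_{-d}^d\|Z^\infty\|_2^2\le Cd\quad\text{for all }d>0 .$$

Let $Y$ be the component of $Z^\infty$ in $\psi^\perp$, mollified in $s$. Then $(\|Y\|_2^2)''\ge2\|Y_s\|_2^2$. A nonnegative convex function on $\mathbb R$ with bounded averages is constant, so $Y_s=0$. Consequently
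$$Z^\infty=Z^0(y)+(a\cos\kappa s+b\sin\kappa s)\,\psi(y).$$

Let $\mathcal Q=\{|y|<\rho,\ |s|<\rho\}$. Along a subsequence, the rescaled functions $1_{\Omega_i}W$ converge boundedly and almost everywhere to $1_{\mathcal Q}\,pU^{p-1}$. The map
$$g\mapsto\frac12\int\operatorname{sgn}(s)\,P_{|s|}g(s)\,ds$$
is compact from $L^2(\mathcal Q)$ to $\dot H^{-1}$, because $L^2(\{|y|<\rho\})$ embeds compactly in $\dot H^{-1}$. It annihilates functions that are even in $s$. So the rescaled $Y_i/H$ converges strongly in $\dot H^{-1}$ to
$$b\int_0^\rho\sin(\kappa s)\,P_s\big(1_{\{|y|<\rho\}}\,pU^{p-1}\psi\big)\,ds .$$
The integrand has norm at most $C\min\{1,s^{1-n/2}\}$. As $\rho\to\infty$, the integral therefore tends to
$$b\kappa(\kappa^2-\Delta_y)^{-1}(pU^{p-1}\psi)=b\kappa\psi .$$

Fix $\rho$ large. By (4.7), (4.15) and (4.17), Lemma 3.1 applies to $w(s_j)$ with $\|g_j\|_*\le CH$ and $d_j\le C\delta H$. Using (4.7) and $m>2$, we obtain
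$$\tfrac12c_0H^2\le\tfrac12K(s_j)=\mathcal E(w(s_j))-kE_0+O(H^m)\le C\delta H^2+o(H^2).$$
This is impossible for small $\delta$, and the proposition is proved. ∎

### 4.3 Proofs of Theorems 1.2 and 1.3

**Proof of Theorem 1.2.** We first reach a contradiction from $e_N\in\Sigma$. Let $\zeta(y)$ be a cutoff at scale $H$ that equals $1$ for $\frac34H\le|y|\le\frac54H$ and is supported in $\frac12H<|y|<2H$. On its support, $w=u_j$. By (4.1) and Proposition 4.3, uniformly for $|s|\le H$,
$$\Big|\int\zeta\tau_j(s)\,dy-\int\zeta\tau_j(\bar s)\,dy\Big|=o(1),\qquad\|w(s)-w(\bar s)\|_2=o(H).$$
The second inequality in (4.4) then gives
$$\Big|\int\zeta\tau_j(s)\,dy\Big|+H^{-2}\int_{\operatorname{supp}\zeta}u_j(s)^2\,dy\le CA^{-2m}+o(1),$$
with $C$ independent of $A$.

In (4.1), take $\phi$ to be the product of $\zeta$ and a cutoff in $s$ that equals $1$ for $|s|\le H/4$ and vanishes for $|s|\ge H$. Since $H^{-1}\int K\to0$, we obtain
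$$H^{-1}\int\phi\,u_j^{p+1}\le CA^{-2m}+o(1).$$
By the first inequality in (4.4) and Lemma 2.3(2), the left side is at least a positive constant depending only on $N$. This is a contradiction for large $A$. Thus $\Sigma=\emptyset$.

Theorem 1.1 now gives (1.2), and it gives (1.4) if $\omega\ne0$. If $\omega=0$, then $u\le C|x|^{\beta-m}$, so $u^{p-1}\in L^q(B_1)$ for some $q>N/2$. Since $u$ is a weak solution in $H^1(B_1)$, it is bounded near $0$, and the origin is removable. ∎

**Proof of Theorem 1.3.** The force is invariant under $u\mapsto r^mu(r\,\cdot)$. By (1.4), it equals the force of $|x|^{-m}\omega_\xi(x/|x|)$. Rotate so that $\xi=e_1\sinh a$ with $a\ge0$. This homogeneous solution is then
$$u^a=\lambda^{m/2}\big(|x|\cosh a-x_1\sinh a\big)^{-m}.$$
By symmetry, its force is parallel to $e_1$ and vanishes at $a=0$.

Put $\dot u=\partial_au^a$, and note that $\partial_1u^a=-\dot u/|x|$. The $a$-derivative of the vector field whose flux is $\mathbf F\cdot e_1$ equals
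$$\dot u\,\nabla\partial_1u^a-\partial_1u^a\,\nabla\dot u+\big[\operatorname{div}(\dot u\nabla u^a)\,e_1-\partial_1(\dot u\nabla u^a)\big].$$
The bracket is the divergence of an antisymmetric tensor, so it has no flux through $\partial B_1$. Therefore
$$\frac d{da}\,\mathbf F(u^a)\cdot e_1=\int_{\partial B_1}\dot u^2>0 .$$
As $a\to\infty$, we have $\omega_\xi\to0$ in $L^2$, and its energy density converges to $E_0\delta_{e_1}$. Hence $\mathbf F(u^a)\cdot e_1\to E_0$. Finally, a removable singularity has zero force. ∎

## Appendix A

**Proof of Lemma 4.1.** After translating and rescaling, we may assume $s_0=0$ and $L=1$. Put $b=\frac14$ and
$$\mathcal P=-\Delta-b(2m-b)|y|^{-2}.$$
Since $b(2m-b)\ge1$, we have $\mathcal Pu\le0$ in $\{H<|y|<1,\ |s|<1\}$. The functions $|y|^{-b}$ and $|y|^{b-2m}$ are positive solutions of $\mathcal P=0$, so the maximum principle holds there.

On functions of $(|y|,s)$, conjugation by $|y|^{-b}$ turns $\mathcal P$ into the negative Laplacian of dimension $N-2b$. Hence
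$$H^{m-b}|y|^{b-2m}+|y|^{-b}\Big(1+\sum_\pm\big(|y|^2+(s\pm1)^2\big)^{-\frac{m-b}2}\Big)$$
is a supersolution. On the boundary it dominates $|y|^{-m}$, and therefore $u$. It follows that, in $\mathcal C=\{|y|<\frac12,\ |s|<\frac12\}$,
$$u^p\le u^p1_{\{|y|\le H\}}+CH^{-m-2}(H/|y|)^{n+2-pb}1_{\{|y|>H\}}+C|y|^{-pb}.$$

By (2.1), the first term has mass at most $CH^{m+1}$ over each $s$-interval of length $H$. The second has mass at most $CH^m$ on each cross-section and decays faster than $|y|^{-n}$. For $|y|\ge2H$, the Newtonian potentials of these two terms are therefore at most $CH^m|y|^{2-n}$, and their convolutions with $|\nabla G|$ are at most $CH^m|y|^{1-n}$. For the third term both convolutions are bounded, since $pb<1$.

Finally, $u-G*(u^p1_{\mathcal C})$ is harmonic in $\mathcal C$ and bounded in $L^1(\mathcal C)$ by (2.1). Interior estimates complete the proof. ∎

## Appendix B

**Proof of Lemma 3.1.** We omit the index $j$, and $\|\cdot\|$ denotes the norm of $\dot H^1$. Write $U_i=U_{z_i,\mu_i}$, $\sigma=\sum U_i$ and $w=\sigma+\phi$.

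By minimizing $\|\phi\|$ over nearby parameters, we may assume that $\phi$ is orthogonal to the tangent space at each $U_i$. This changes the rescaled parameters by $o(1)$, and hence changes $d$ by $o(\|g\|_*)$. Put
$$Q=\sum_{i\ne l}\int U_i^pU_l\to0 .$$

By convexity, $\sigma^{p+1}=\sum_iU_i\sigma^p\ge\sum_iU_i^{p+1}+p\sum_{i\ne l}U_i^pU_l$. Therefore
$$\mathcal E(\sigma)\le kE_0+\Big(\frac12-\frac p{p+1}\Big)Q=kE_0-\frac Qn.\tag{B.1}$$
Next, $f=\sigma^p-\sum U_i^p$ satisfies $f^{(p+1)/p}\le f\sigma\le C\sum_{i\ne l}U_i^pU_l$. Since $\mathcal E'(\sigma)=-f$,
$$\|\mathcal E'(\sigma)\|_*\le CQ^{p/(p+1)}=o(Q^{1/2}).\tag{B.2}$$

Let $\mathcal L_\sigma=-\Delta-p\sigma^{p-1}$. For large $j$ we have $\|\phi\|\le C(n,k)\|\mathcal L_\sigma\phi\|_*$. Otherwise there would be a sequence with $\|\phi\|=1$, the same orthogonality, and $\mathcal L_\sigma\phi\to0$. Its weak limit at each bubble lies in the kernel of $\mathcal L$ and is orthogonal to that kernel, so it vanishes. Then $\int\sigma^{p-1}\phi^2\to0$ and $\langle\mathcal L_\sigma\phi,\phi\rangle\to1$, a contradiction.

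Since $\mathcal E''$ is uniformly continuous on bounded sets, (B.2) now gives
$$\mathcal L_\sigma\phi=g+o\big(\|g\|_*+Q^{1/2}\big),\qquad\|\phi\|\le C\|g\|_*+o(Q^{1/2}).\tag{B.3}$$

Let $\psi_i=\mu_i^{-m}\psi((\cdot-z_i)/\mu_i)$. By (3.1), these functions are asymptotically orthogonal, and $\mathcal L_\sigma\psi_i=-\kappa^2\mu_i^{-2}\psi_i+o(1)$ in $\dot H^{-1}$. In particular, $\mathcal L_\sigma$ is negative on their span. By the definition of $d$ and (B.3), there is $\Psi$ in this span such that
$$\mathcal L_\sigma\phi=\mathcal L_\sigma\Psi+\varrho,\qquad\|\Psi\|\le C\|g\|_*,\qquad\|\varrho\|_*\le d+o\big(\|g\|_*+Q^{1/2}\big).$$
By the symmetry of $\mathcal L_\sigma$,
$$\langle\mathcal L_\sigma\phi,\phi\rangle=\langle\mathcal L_\sigma\Psi,\Psi\rangle+\langle\varrho,\phi+\Psi\rangle\le Cd\|g\|_*+o\big(\|g\|_*^2+Q\big).$$
Insert this and (B.1)–(B.3) into the expansion
$$\mathcal E(w)=\mathcal E(\sigma)+\langle\mathcal E'(\sigma),\phi\rangle+\tfrac12\langle\mathcal L_\sigma\phi,\phi\rangle+o(\|\phi\|^2).$$
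The term $-Q/n$ absorbs $o(Q)$, and the lemma follows. ∎

## References

[1] P. Aviles, Local behavior of solutions of some elliptic equations, *Comm. Math. Phys.* 108 (1987), 177–192.

[2] A. Bahri and J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, *Comm. Pure Appl. Math.* 41 (1988), 253–294.

[3] G. Bianchi and H. Egnell, A note on the Sobolev inequality, *J. Funct. Anal.* 100 (1991), 18–24.

[4] M.-F. Bidaut-Véron and L. Véron, Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations, *Invent. Math.* 106 (1991), 489–539.

[5] S. Brendle, Convergence of the Yamabe flow for arbitrary initial energy, *J. Differential Geom.* 69 (2005), 217–278.

[6] L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, *Comm. Pure Appl. Math.* 42 (1989), 271–297.

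[7] M. del Pino, M. Musso and F. Pacard, Bubbling along boundary geodesics near the second critical exponent, *J. Eur. Math. Soc.* 12 (2010), 1553–1605.

[8] H. Fu, W. Wang and Z. Zhang, Quantitative stratification and sharp regularity estimates for supercritical semilinear elliptic equations, arXiv:2408.06726.

[9] B. Gidas and J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, *Comm. Pure Appl. Math.* 34 (1981), 525–598.

[10] T. Jin, J. Xiong and N. Zhou, Łojasiewicz–Simon inequalities near bubbling configurations for the Yamabe functional on bounded domains, arXiv:2608.30173.

[11] F.-H. Lin and T. Rivière, Energy quantization for harmonic maps, *Duke Math. J.* 111 (2002), 177–193.

[12] P.-L. Lions, Isolated singularities in semilinear problems, *J. Differential Equations* 38 (1980), 441–450.

[13] E. Mitidieri, The Lane–Emden conjecture via the Rellich identity and De Giorgi–Stampacchia truncations, arXiv:2612.18920.

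[14] M. Obata, The conjectures on conformal transformations of Riemannian manifolds, *J. Differential Geom.* 6 (1971), 247–258.

[15] OpenAI, The subcritical Hénon–Lane–Emden conjecture, preprint, September 2026, github.com/openai/math.

[16] F. Pacard, Partial regularity for weak solutions of a nonlinear elliptic equation, *Manuscripta Math.* 79 (1993), 161–172.

[17] L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, *Ann. of Math.* 118 (1983), 525–571.

[18] M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, *Math. Z.* 187 (1984), 511–517.

[19] K. Wang and J. Wei, Analysis of blow-up locus and existence of weak solutions for nonlinear supercritical problems, *Int. Math. Res. Not.* (2015).

[20] K. Wang and J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.

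[21] M. Xu and H. Yang, On the structure of isolated singularities for semilinear elliptic equations, arXiv:2608.08573.
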